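\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Filling symplectic 4-manifolds by balls, up to deformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The study of hypersymplectic structures grew out of a folklore conjecture: a symplectic 4-manifold with $c_1=0$ and $b_+=3$ should be K\"ahler. That conjecture predicts that volume is the only obstruction to packing such a manifold by balls. We prove this prediction up to deformation of the symplectic form, with no assumption on $c_1$ or $b_+$. If a closed symplectic 4-manifold is neither rational nor ruled, its form can be deformed until any prescribed finite collection of balls occupies all but an arbitrarily small part of the volume. For a single ball this holds for every closed symplectic 4-manifold except $S^2\times S^2$. The cohomology class of the new form can be prescribed, to any accuracy, apart from $b_+-1$ angles. A second symplectic form, making a definite pair with the first, fixes one of these angles.
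\end{abstract}

\section{Summary of contents}

The report of Fine and Yao \cite{FY} is organised around three problems: the folklore conjecture on symplectic 4-manifolds with $c_1=0$, Donaldson's conjecture on hypersymplectic structures, and convergence of the hypersymplectic flow. The second has recently been solved \cite{O2}. This article does not settle either of the other two. It uses the analysis developed for that solution to prove, up to deformation, one of the predictions of the folklore conjecture. The proof applies to symplectic 4-manifolds in general.

The question and the earlier work on it are described in \S\ref{motivation}. The tools taken from the literature are stated in \S\ref{known}. The following results are proved in \S\ref{new}.
\begin{itemize}
\item Theorem~\ref{packing}: outside the rational and ruled cases, any finite collection of balls nearly fills some deformation of the symplectic form.
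\item Theorem~\ref{classes}: on a minimal manifold, the anti-self-dual part of the cohomology class can be prescribed at the same time.
\item Corollary~\ref{one-ball}: $S^2\times S^2$ is the only closed symplectic 4-manifold which cannot be deformed so that one ball nearly fills it.
\item Theorem~\ref{pairs}: a definite pair gives control of one more parameter of the class.
\end{itemize}

\section{Motivation}\label{motivation}

\subsection{Definite families of symplectic forms}

Manifolds are closed and connected. Two symplectic forms are \emph{deformation equivalent} if they are joined by a path of symplectic forms, along which the cohomology class may vary. The term \emph{rational or ruled} covers $\CP^2$, symplectic $S^2$-bundles over surfaces, and their blow-ups.

\begin{conjecture}[Folklore, see \cite{FY}]\label{folklore}
Let $(M,\omega)$ be a symplectic 4-manifold with $c_1=0$ and $b_+=3$. Then $\omega$ is a K\"ahler form, so that $M$ is a K3 surface or a torus.
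\end{conjecture}

\begin{definition}
A pair or triple of closed 2-forms on a 4-manifold is \emph{definite} if every non-trivial constant linear combination of them is symplectic. Definite triples are also called \emph{hypersymplectic structures}.
\end{definition}

A definite pair trivialises the canonical bundle, so its members have $c_1=0$. Donaldson \cite{D} proposed definite triples as a test case for Conjecture~\ref{folklore}. By the theorem of \cite{O2}, every definite triple can be deformed, with fixed cohomology classes, to one spanning a hyperk\"ahler structure. Conjecture~\ref{folklore} therefore holds for any form belonging to such a triple. It is natural to ask which properties of K\"ahler K3 surfaces and tori can be proved with only one or two forms.

\subsection{Ball packings}

Write $B(a)\subset\R^4$ for the closed ball of radius $\sqrt{a/\pi}$ with its standard symplectic form. We measure volume by $\int\omega^2$, so $B(a)$ has volume $a^2$. If $B(a_1)\sqcup\dots\sqcup B(a_N)$ embeds symplectically in $(M,\omega)$, then
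\begin{equation}\label{volume}
a_1^2+\dots+a_N^2<\int_M\omega^2 .
\end{equation}
The closest earlier results on the converse are as follows.
\begin{enumerate}
\item Rational and ruled manifolds have further obstructions, coming from pseudoholomorphic spheres. These were found by Gromov \cite{G}, McDuff--Polterovich \cite{MP} and Biran \cite{B1}.
\item When $b_+=1$, Seiberg--Witten wall-crossing supplies many curves along which the symplectic form can be inflated. Biran \cite{B1} used this to show that exceptional spheres and volume give the only obstructions. When $b_+>1$ this supply of curves is absent.
\item For K\"ahler tori and K3 surfaces, \eqref{volume} is sufficient. This is due to Latschev--McDuff--Schlenk \cite{LMS} and Entov--Verbitsky \cite{EV}, and it rests on the description of the K\"ahler cone of a blow-up. So Conjecture~\ref{folklore} predicts that \eqref{volume} is sufficient whenever $c_1=0$ and $b_+=3$.
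\item On an arbitrary symplectic 4-manifold, \eqref{volume} is sufficient for a large enough number of equal balls, by Biran \cite{B2} and Buse--Hind--Opshtein \cite{BHO}. The number needed depends on $(M,\omega)$, and these results do not cover one large ball.
\end{enumerate}

The obstructions in item 1 are carried by Gromov--Witten invariants, so they persist as $\omega$ is deformed. This suggests the following question, which we answer negatively.

\begin{question}
Suppose $(M,\omega)$ is neither rational nor ruled. Can there be a collection of balls which misses a definite fraction of the volume, for every form in the deformation class of $\omega$ and every embedding?
\end{question}

\section{Positive currents and the taming cone}\label{known}

\subsection{Duality}

Let $X$ be a 4-manifold with an almost complex structure $J$ tamed by a symplectic form $\Omega_0$. We write $u\cdot v$ for the intersection form on $H^2(X;\R)$ and identify surfaces with their Poincar\'e duals.

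A 2-current $T$ is \emph{positive} if $T(\xi)\geqslant0$ for every 2-form $\xi$ which is non-negative on complex lines. A closed current has a class $[T]$, defined by $[T]\cdot[\xi]=T(\xi)$ for closed $\xi$. Put
\begin{align*}
\cP&=\{[T]: T\text{ is closed and positive}\},\\
\cP^*&=\{u: u\cdot y\geqslant0\text{ for all }y\in\cP\},\\
\cK&=\{[\Omega]:\Omega\text{ is closed and tames }J\}.
\end{align*}

\begin{lemma}[Sullivan \cite{S}]\label{duality}
The convex cone $\cP$ is closed. A class $u$ lies in $\cK$ if and only if $u\cdot y>0$ for every non-zero $y\in\cP$. In particular, if $u\in\cP^*$, then $u+\delta[\Omega_0]\in\cK$ for all $\delta>0$, and $u^2\geqslant0$.
\end{lemma}

\begin{proof}
The mass of a positive current is comparable to $T(\Omega_0)$. So the closed positive currents with $T(\Omega_0)=1$ form a weakly compact convex set. Their classes form a compact convex subset of the hyperplane $y\cdot[\Omega_0]=1$. The cone over this subset is $\cP$, which is therefore closed.

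A taming form is strictly positive on every non-zero positive current. Conversely, suppose $u\notin\cK$. Then the affine space of representatives of $u$ misses the open convex cone of forms which are positive on complex lines. The Hahn--Banach theorem gives a non-zero positive current $T$ which vanishes on exact forms and has $[T]\cdot u\leqslant0$. Its class is non-zero because $T(\Omega_0)>0$.

The last assertion follows, since a taming form has positive square.
\end{proof}

\subsection{Intersections of currents}

The main analytic input is an almost complex version of Siu's decomposition, together with positivity of intersections for the diffuse part. By an \emph{irreducible curve} we mean the image of a simple $J$-holomorphic map from a closed connected Riemann surface.

\begin{theorem}[{\cite[\S\S3--6]{O1}, \cite[\S\S3--4]{O2}}]\label{siu}
Let $T$ be a closed positive current on a tamed almost complex 4-manifold. There are at most countably many irreducible curves $C_j$, numbers $c_j>0$ and a closed positive current $R$ such that
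\[
[T]=[R]+\sum_j c_j[C_j],
\]
and $[R]\cdot[T']\geqslant0$ for every closed positive current $T'$.
\end{theorem}

In \cite{O1,O2} this appears as a sequence of steps, so we indicate how they fit together. The trace measure $\mu_T$ has quadratic growth and a density $\theta_T(x)=\lim_{r\to0}r^{-2}\mu_T(B_r(x))$. The restrictions of $T$ to $\{\theta_T>0\}$ and $\{\theta_T=0\}$ are both closed, and the second is $R$. The superlevel sets of the density carry integral cycles. These are unions of curves by the theorems of Preiss and Rivi\`ere--Tian, and they give the sum over $C_j$.

For closed positive currents $S\leqslant S'$, the regularised pairing estimate of \cite[\S4]{O1} gives
\begin{equation}\label{pairing}
[S]\cdot[S']\geqslant-Cr^{-2}\iint\bigl(1+d(x,y)/r\bigr)^{-6}\,d\mu_{S'}(x)\,d\mu_S(y).
\end{equation}
The integral in $x$, multiplied by $r^{-2}$, is uniformly bounded. It tends to zero with $r$ wherever $\theta_{S'}(y)=0$. Take $S=R$ and $S'=R+sT'$. The set $\{\theta_{T'}>0\}$ has $\sigma$-finite two-dimensional Hausdorff measure, so it is null for the zero-density measure $\mu_R$. Hence \eqref{pairing} gives $[R]\cdot[R+sT']\geqslant0$, and we let $s\to\infty$.

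\subsection{Exceptional spheres}

An \emph{exceptional sphere} is an embedded symplectic sphere of square $-1$. We use three standard facts, for which see \cite{M1,M2,MS,W}.
\begin{enumerate}
\item[(F1)] Blowing down an exceptional sphere of area $a$ replaces it by an embedded $B(a)$ and leaves its complement unchanged. This reverses blowing up, and both operations can be performed in smooth families.
\item[(F2)] Distinct irreducible $J$-curves have non-negative intersection number. If the manifold is neither rational nor ruled, distinct $J$-holomorphic exceptional spheres are disjoint.
\item[(F3)] A simple $J$-curve of genus $g$ in the class $A$ has index $\operatorname{ind}=2(c_1(A)+g-1)$. The adjunction formula reads
\begin{equation}\label{adjunction}
A^2=2d+\tfrac12\operatorname{ind}+g-1,
\end{equation}
where the integer $d\geqslant0$ vanishes exactly when the curve is embedded. If $J$ is generic on an open set, all simple curves meeting that set have $\operatorname{ind}\geqslant0$. In a generic one-parameter family they have $\operatorname{ind}\geqslant-1$, and so again $\operatorname{ind}\geqslant0$ by parity.
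\end{enumerate}

\section{New results}\label{new}

\subsection{Null classes on the boundary of the taming cone}

As in \cite{MP}, a packing which nearly fills $M$ corresponds to a symplectic form of very small volume on a blow-up of $M$. So we look for classes of square zero in the closure of the taming cone, with prescribed values on the exceptional spheres.

When $b_+=1$, such a class is determined by its anti-self-dual part. When $b_+>1$, there is a sphere of candidates for the self-dual part. We find the right one by projecting onto the convex cone $\cP$. This device comes from Moreau's decomposition \cite{Mo} and Minty's parametrisation of maximal monotone sets \cite{Mi}. It is a cohomological counterpart of Donaldson's use of submanifolds with negative chords \cite{D}.

In this subsection $(X,J)$ is tamed and has only finitely many irreducible curves of negative square. Their classes are denoted by $D_1,\dots,D_l$.

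\begin{lemma}\label{zariski}
Every $y\in\cP$ can be written as $y=q+\sum c_iD_i$, with $c_i\geqslant0$ and $q\in\cP\cap\cP^*$.
\end{lemma}

\begin{proof}
Let $C$ be an irreducible curve with $C^2\geqslant0$. It pairs non-negatively with every irreducible curve by (F2), and with the diffuse part of every closed positive current by Theorem~\ref{siu}. So $[C]\in\cP\cap\cP^*$.

Now decompose a current in the class $y$ as in Theorem~\ref{siu}. Let $q$ be the sum of $[R]$ and the terms $c_j[C_j]$ with $C_j^2\geqslant0$. Since $\cP\cap\cP^*$ is a closed convex cone, it contains $q$.
\end{proof}

A \emph{splitting} is an orthogonal decomposition $H^2(X;\R)=H^+\oplus H^-$ into a positive definite and a negative definite subspace. We write $u=u^++u^-$ accordingly.

\begin{proposition}\label{null}
Fix a splitting with $D_1,\dots,D_l\in H^-$. Let $z\in H^-$ satisfy $z\cdot D_i\geqslant0$ for all $i$. Then there is a unique $k\in\cP$ with
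\[
k^-=z,\qquad k^2=0 .
\]
Moreover, $k\in\cP^*$.
\end{proposition}

\begin{proof}
Consider the Euclidean inner product $\langle u,v\rangle=u^+\cdot v^+-u^-\cdot v^-$. Let $y$ be the point of the closed convex cone $\cP$ nearest to $2z$. Then
\begin{equation}\label{nearest}
\langle y-2z,v\rangle\geqslant0\quad\text{for all }v\in\cP,\qquad \langle y-2z,y\rangle=0 .
\end{equation}
Define $k=y^++2z-y^-$. For every class $v$ we have $k\cdot v=\langle y-2z,v\rangle$. So \eqref{nearest} says that
\[
k\in\cP^*,\qquad k\cdot y=0 .
\]
In particular $k^2\geqslant0$, by Lemma~\ref{duality}.

We claim that $y^2\geqslant0$ as well. Write $y=q+\sum c_iD_i$ as in Lemma~\ref{zariski}. Every term on the right of
\[
0=k\cdot q+\sum c_i\,k\cdot D_i
\]
is non-negative, so $k\cdot D_i=0$ whenever $c_i>0$. We have $k+y=2y^++2z$, and $D_i$ is orthogonal to $H^+$. For these values of $i$ it follows that
\[
y\cdot D_i=(k+y)\cdot D_i=2z\cdot D_i\geqslant0 .
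\]
Also $y\cdot q\geqslant0$, because $q\in\cP^*$. Hence $y^2=y\cdot q+\sum c_i\,y\cdot D_i\geqslant0$, as claimed.

We now have $(k-y)^2=k^2+y^2\geqslant0$. But $k-y=2(z-y^-)$ lies in the negative definite space $H^-$. Therefore $k=y$. This shows that $k\in\cP\cap\cP^*$, that $k^-=z$, and that $k^2=k\cdot y=0$.

For uniqueness, suppose $k'\in\cP$ has square zero and $(k')^-=z$. Then $k-k'\in H^+$, whereas $(k-k')^2=-2k\cdot k'\leqslant0$. So $k'=k$.
\end{proof}

\subsection{Packing after deformation}

We can now prove the main result, together with its refinement for minimal manifolds.

\begin{theorem}\label{packing}
Let $(M,\omega)$ be a symplectic 4-manifold which is neither rational nor ruled. Let $a_1,\dots,a_N>0$ and $\epsilon>0$. There is a symplectic form $\omega'$, deformation equivalent to $\omega$, such that $B(a_1)\sqcup\dots\sqcup B(a_N)$ embeds symplectically in $(M,\omega')$ and
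\[
\int_M(\omega')^2<a_1^2+\dots+a_N^2+\epsilon .
\]
\end{theorem}

\begin{theorem}\label{classes}
Suppose in addition that $(M,\omega)$ is minimal. Fix any splitting $H^2(M;\R)=H^+\oplus H^-$ and any $h\in H^-$. There is a class $p\in H^+$ with
\[
(p+h)^2=a_1^2+\dots+a_N^2
\]
and the following property. For every $\delta>0$, the class $p+h+\delta[\omega]$ contains a symplectic form which is deformation equivalent to $\omega$ and admits an embedding of $B(a_1)\sqcup\dots\sqcup B(a_N)$.
\end{theorem}

The length of $p$ is determined by the data, so only its direction in $S^{b_+-1}$ is left unspecified.

\begin{proof}[Proof of Theorems \ref{packing} and \ref{classes}]
\emph{Step 1. Choosing the almost complex structure.}
Blow up $N$ disjoint balls of a small capacity $b$. This gives a symplectic manifold $(X,\Omega_0)$ with exceptional spheres $E_1,\dots,E_N$, and
\[
H^2(X;\R)=H^2(M;\R)\oplus\langle E_1,\dots,E_N\rangle,\qquad [\Omega_0]=[\omega]-b\sum E_i .
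\]
The manifold $X$ is again neither rational nor ruled. Choose $J$ tamed by $\Omega_0$ which makes each $E_i$ holomorphic and is generic on their complement.

Every irreducible curve other than the $E_i$ has non-negative index, by (F3). If its square is negative, then \eqref{adjunction} forces $g=d=\operatorname{ind}=0$, so it is an exceptional sphere. By (F2), the negative curves are therefore disjoint exceptional spheres. Their classes are linearly independent, so there are finitely many of them. List them as
\[
E_1,\dots,E_N,\;F_1,\dots,F_m .
\]
The classes $F_j$ lie in $H^2(M;\R)$ and span a negative definite subspace. The spheres $F_j$ survive when the $E_i$ are blown down, so $m=0$ if $M$ is minimal.

\emph{Step 2. Finding the class.}
For Theorem~\ref{classes}, use the given splitting and the given $h$. For Theorem~\ref{packing}, choose any splitting of $H^2(M;\R)$ with $F_1,\dots,F_m\in H^-$, and put $h=0$. In both cases extend the splitting to $X$ by adding the $E_i$ to the negative subspace. The class
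\[
z=h-\sum a_iE_i
\]
satisfies $z\cdot E_i=a_i>0$ and $z\cdot F_j=0$. Proposition~\ref{null} gives $p\in H^+$ such that
\[
k=p+h-\sum a_iE_i
\]
lies in $\cP^*$ and has square zero. The last condition says that $(p+h)^2=\sum a_i^2$.

By Lemma~\ref{duality}, for each $\delta>0$ there is a symplectic form $\Omega_1$ which tames $J$ and represents
\begin{equation}\label{class}
k+\delta[\Omega_0]=\bigl(p+h+\delta[\omega]\bigr)-\sum(a_i+\delta b)E_i .
\end{equation}

\emph{Step 3. Blowing down.}
The forms $\Omega_s=(1-s)\Omega_0+s\Omega_1$, for $s\in[0,1]$, all tame $J$. So they are symplectic, and each $E_i$ is an exceptional sphere for all of them. Blow down the $E_i$ in this family, making the choice at $s=0$ which recovers $(M,\omega)$. The result is a smooth fibre bundle over $[0,1]$ with a symplectic form on each fibre. Trivialising it gives a path of symplectic forms on $M$ from $\omega$ to a form $\omega'$.

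By (F1) and \eqref{class}, we have $[\omega']=p+h+\delta[\omega]$, and $(M,\omega')$ contains disjoint balls of capacities $a_i+\delta b>a_i$. This proves Theorem~\ref{classes}. As $\delta\to0$, the volume $[\omega']^2$ tends to $\sum a_i^2$, which proves Theorem~\ref{packing}.
\end{proof}

For one ball, the rational and ruled manifolds are covered by known results, and we obtain a complete answer.

\begin{corollary}\label{one-ball}
Let $(M,\omega)$ be any symplectic 4-manifold. Take the supremum of $a^2/\int_M(\omega')^2$ over all forms $\omega'$ deformation equivalent to $\omega$ and all symplectic embeddings of $B(a)$ in $(M,\omega')$. This supremum is $1/2$ if $M$ is diffeomorphic to $S^2\times S^2$, and $1$ otherwise.
\end{corollary}

\begin{proof}
By Theorem~\ref{packing} we may assume that $M$ is rational or ruled. If the supremum is $1$ for some manifold, then it is $1$ for all its blow-ups. Indeed, a path of forms lifts to sufficiently small blow-ups, and at the end of the path these can be made outside a given ball.

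By the classification of rational and ruled symplectic manifolds (see \cite{MS,W}), every such manifold other than $S^2\times S^2$ is obtained by zero or more blow-ups from $\CP^2$ or from an $S^2$-bundle over a surface of positive genus. In $\CP^2$ the complement of a line is an open ball, so the supremum is $1$. On an $S^2$-bundle over a surface of positive genus, the deformation class contains a form with fibre area $1$ and volume $1$. This form admits an embedding of $B(a)$ for every $a<1$, by \cite{B1} (see also \cite{Sch}).

Finally, every symplectic form on $S^2\times S^2$ is diffeomorphic to a product form, with factors of areas $u\leqslant v$, say. Its volume is $2uv$ and its Gromov width is $u$, by \cite{G}. The ratio $u^2/2uv$ has maximum $1/2$.
\end{proof}

\begin{remark}
The form $\omega'$ in Theorem~\ref{packing} depends on $\epsilon$ and on the $a_i$. We do not claim that the supremum in Corollary~\ref{one-ball} is always attained, because the argument does not show that the limiting class $p+h$ is symplectic.
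\end{remark}

\subsection{Definite pairs}

For a manifold as in Conjecture~\ref{folklore}, Theorem~\ref{classes} leaves two angles undetermined. For a member of a definite triple no change of class is needed, by \cite{O2} together with \cite{LMS,EV}. Our last result treats the case in between.

\begin{theorem}\label{pairs}
Let $(\alpha,\beta)$ be a definite pair on $M$, and put $\omega_\theta=\cos\theta\,\alpha+\sin\theta\,\beta$. Fix a splitting for which $H^+$ contains the plane $\Pi=\langle[\alpha],[\beta]\rangle$. Let $h\in H^-$, let $u\in\Pi$ be non-zero, and let $a_1,\dots,a_N>0$. Then for some $\theta$ the conclusion of Theorem~\ref{classes} holds for $\omega=\omega_\theta$, with a class $p$ whose orthogonal projection to $\Pi$ is a positive multiple of $u$.
\end{theorem}

\begin{proof}
Since $c_1=0$, the intersection form is even and $M$ is minimal. Since $b_+\geqslant2$, it is neither rational nor ruled.

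Perform Step 1 of the previous proof for the whole loop $\omega_\theta$. This gives a bundle over the circle with symplectic fibres $(X_\theta,\Omega_\theta)$. Its monodromy acts trivially on $H^2$, and
\[
[\Omega_\theta]=[\omega_\theta]-b\sum E_i .
\]
Choose a generic family of tamed structures $J_\theta$ making the $E_i$ holomorphic. By the one-parameter statement in (F3), the $E_i$ are the only negative curves for every $\theta$. Proposition~\ref{null} then gives a unique null class
\[
k_\theta=p_\theta+h-\sum a_iE_i\in\cP(J_\theta),\qquad p_\theta\in H^+ .
\]

We claim that $k_\theta$ is continuous in $\theta$. The length of $p_\theta$ is constant, so the classes $k_\theta$ are bounded. Suppose $\theta_n\to\theta$, and trivialise the bundle near $\theta$. Positive currents representing $k_{\theta_n}$ have bounded mass, so a subsequence converges to a closed $J_\theta$-positive current. Its class has square zero and anti-self-dual part $h-\sum a_iE_i$. By uniqueness this class is $k_\theta$, and the claim follows.

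Since $\Omega_\theta$ tames $J_\theta$ and $k_\theta\neq0$, we have
\[
0<k_\theta\cdot[\Omega_\theta]=p_\theta\cdot[\omega_\theta]-b\sum a_i .
\]
So the projection $\pi_\theta$ of $p_\theta$ to $\Pi$ satisfies $\pi_\theta\cdot[\omega_\theta]>0$. Straight segments therefore give a homotopy in $\Pi\setminus\{0\}$ between the loops $\pi_\theta$ and $[\omega_\theta]$. The second loop winds once around the origin, so the first meets the ray through $u$. Choose a value of $\theta$ at which it does so, and finish as in Steps 2 and 3 above.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{B1} P.~Biran, Symplectic packing in dimension 4, \emph{Geom. Funct. Anal.} 7 (1997).
\bibitem{B2} P.~Biran, A stability property of symplectic packing, \emph{Invent. Math.} 136 (1999).
\bibitem{BHO} O.~Buse, R.~Hind and E.~Opshtein, Packing stability for symplectic 4-manifolds, \emph{Trans. Amer. Math. Soc.} 368 (2016).
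\bibitem{D} S.~K.~Donaldson, Two-forms on four-manifolds and elliptic equations, in \emph{Inspired by S.~S.~Chern}, World Scientific, 2006.
\bibitem{EV} M.~Entov and M.~Verbitsky, Unobstructed symplectic packing for tori and hyper-K\"ahler manifolds, \emph{J. Topol. Anal.} 8 (2016).
\bibitem{FY} J.~Fine and C.~Yao, A report on the hypersymplectic flow, arXiv:2001.11755.
\bibitem{G} M.~Gromov, Pseudo holomorphic curves in symplectic manifolds, \emph{Invent. Math.} 82 (1985).
\bibitem{LMS} J.~Latschev, D.~McDuff and F.~Schlenk, The Gromov width of 4-dimensional tori, \emph{Geom. Topol.} 17 (2013).
\bibitem{M1} D.~McDuff, The structure of rational and ruled symplectic 4-manifolds, \emph{J. Amer. Math. Soc.} 3 (1990).
\bibitem{M2} D.~McDuff, Immersed spheres in symplectic 4-manifolds, \emph{Ann. Inst. Fourier} 42 (1992).
\bibitem{MP} D.~McDuff and L.~Polterovich, Symplectic packings and algebraic geometry, \emph{Invent. Math.} 115 (1994).
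\bibitem{MS} D.~McDuff and D.~Salamon, \emph{Introduction to Symplectic Topology}, third edition, Oxford University Press, 2017.
\bibitem{Mi} G.~J.~Minty, Monotone (nonlinear) operators in Hilbert space, \emph{Duke Math. J.} 29 (1962).
\bibitem{Mo} J.-J.~Moreau, D\'ecomposition orthogonale d'un espace hilbertien selon deux c\^ones mutuellement polaires, \emph{C. R. Acad. Sci. Paris} 255 (1962).
\bibitem{O1} OpenAI, Taming implies compatibility on four-manifolds, preprint, version of 23 September 2026, \texttt{github.com/openai/math}.
\bibitem{O2} OpenAI, Deforming hypersymplectic four-manifolds to hyperk\"ahler triples, preprint, version of 23 September 2026, \texttt{github.com/openai/math}.
\bibitem{Sch} F.~Schlenk, Packing symplectic manifolds by hand, \emph{J. Symplectic Geom.} 3 (2005).
\bibitem{S} D.~Sullivan, Cycles for the dynamical study of foliated manifolds and complex manifolds, \emph{Invent. Math.} 36 (1976).
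\bibitem{W} C.~Wendl, \emph{Holomorphic Curves in Low Dimensions}, Lecture Notes in Mathematics 2216, Springer, 2018.
\end{thebibliography}

\end{document}
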